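\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathcal{C}}
\def\k{\mathbf{k}}
\def\1{\mathbf{1}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\inv{\mathrm{inv}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Ann{\mathrm{Ann}}

\begin{document}

\title[A Slice Theorem in Braided Tensor Categories]{A Slice Theorem in Braided Tensor Categories and the Stable Homology of Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analog of Luna's slice theorem for an object $X$ of a braided fusion category. It applies to the symmetric algebra of $X$ and also to its derived version, the homology $H_i(B_n;X^{\otimes n})$ of the braid groups. Near a point $X\to R$ with $R$ separable, this homology depends only on the largest local quotient of the $R$-module $R\otimes X$. This carries the Landesman--Levy description of the stable homology of Hurwitz spaces over to arbitrary braided fusion categories. In characteristic zero it determines exactly when the stable homology is $S^n(X)$ tensored with the homology of a circle. The proof needs the Hilbert basis theorem and the finite generation of invariants, which we obtain in braided finite tensor categories without using a fiber functor.
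\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Throughout, $\k$ is an algebraically closed field and $\C$ is a braided finite tensor category over $\k$, with unit $\1$ and braiding $c$ (see \cite{EGNO}). It is a \emph{braided fusion category} if it is semisimple. Algebras and modules are taken in the ind-completion of $\C$, and modules are left modules unless stated otherwise.

An algebra $A$ with multiplication $m$ is \emph{commutative} if $m\circ c_{A,A}=m$. Its left ideals are then two-sided, and its \emph{invariants} $A^{\inv}=\Hom(\1,A)$ form a commutative $\k$-algebra which is central in $A$. For $X\in\C$, the braid group $B_n$ acts on $X^{\otimes n}$. Let $S^n(X)$ be the coinvariants. Then $S(X)=\bigoplus_n S^n(X)$ is the free commutative algebra on $X$. A commutative algebra is \emph{finitely generated} if it is a quotient of some $S(X)$. It is \emph{Noetherian} if its finitely generated modules, i.e., the quotients of the modules $A\otimes Y$ with $Y\in\C$, satisfy the ascending chain condition.

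A nonzero algebra $R$ is \emph{simple} if its only ideals are $0$ and $R$. It is \emph{separable} if $m:R\otimes R\to R$ splits as a morphism of bimodules. In a fusion category of characteristic $0$, simple algebras of finite length are separable (\cite[Theorem 7.1]{CSZ}, \cite[Proposition 2.7]{DMNO}). A module $M$ over a commutative algebra $R$ is \emph{local} if its action $\mu$ satisfies $\mu\circ c_{M,R}\circ c_{R,M}=\mu$. If $\C$ is fusion and $R\in\C$ is simple, commutative and separable, the local modules of finite length form a braided fusion category $\C_R^0$, with tensor product $\otimes_R$ and unit $R$ (see \cite{Pa,KO,SY}).

\begin{example}\label{first}
\begin{enumerate}
\item[(a)] Let $\C=\mathrm{Rep}(G)$ for a finite group $G$, in characteristic $0$. The simple commutative algebras are the algebras of functions on the orbits $G/H$, and $\C_R^0=\mathrm{Rep}(H)$.
\item[(b)] Let $\C$ be the Drinfeld center of $\mathrm{Rep}(G)$ and let $X$ be the span of a union of conjugacy classes. Then $H_i(B_n;X^{\otimes n})$ is the homology of the Hurwitz space of marked $G$-covers of the disc with $n$ branch points and monodromy in these classes.
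\item[(c)] Let $\C$ be the fusion category of a simple Lie algebra at a positive integer level. The spaces $\Hom(Y,X^{\otimes n})$ are the conformal blocks of genus zero. The braid groups usually act on them with infinite image.
\end{enumerate}
\end{example}

\subsection{} Venkatesh \cite{V} conjectured that the Hilbert basis theorem and the finite generation of invariants hold in every \emph{symmetric} finite tensor category of positive characteristic. He proved this for categories with a fiber functor to $\mathrm{Ver}_p$, which include the symmetric fusion categories. The conjecture is now a theorem. Every such category has a fiber functor to a higher Verlinde category \cite{OAI,CF}, and the necessary properties of these categories are proved in \cite{C,CFNO}.

That method is not available when the braiding is not symmetric, and the braided case has a further feature. Even in characteristic $0$, the coinvariants $S^n(X)=H_0(B_n;X^{\otimes n})$ are accompanied by higher homology. In Example \ref{first}(b), Ellenberg, A.~Venkatesh and Westerland \cite{EVW} proved that this homology stabilizes under a non-splitting condition, and Bianchi and Miller \cite{BM} proved that it is always finitely generated over $S(X)$. Finding the stable \emph{value} is a separate problem. Landesman and Levy solved it for Hurwitz spaces of racks \cite{LL1,LL2,LL3}, and deduced the Cohen--Lenstra moments over function fields. For more general braided vector spaces there are vanishing and stability theorems of Ellenberg and Shusterman \cite{ES} and of Ma \cite{M1,M2}.

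Our main goal is to describe the stable value in an arbitrary braided fusion category, where there need not be any rack or covering space. We treat this as a problem in invariant theory.

\subsection{} We first need the following foundation.

\begin{theorem}\label{Hilb}
Let $A$ be a finitely generated commutative algebra in a braided finite tensor category $\C$.
\begin{enumerate}
\item[(a)] $A$ is Noetherian.
\item[(b)] If $\C$ is semisimple or $\mathrm{char}\,\k>0$, then $A^{\inv}$ is finitely generated and $A$ is a finite $A^{\inv}$-module.
\end{enumerate}
\end{theorem}

In particular, Venkatesh's conjecture can be proved without the classification of symmetric tensor categories. An example in \cite[\S1.4]{V} shows that the hypothesis in (b) cannot be dropped. For module algebras over Hopf algebras, this kind of commutativity was introduced by Cohen and Westreich \cite{CW}. Integrality over the invariants has been studied in that setting, in connection with polynomial identities, by Cohen--Westreich--Zhu, Eryashkin, Etingof and Skryabin (see the survey \cite{Sk}). Our proof of Theorem \ref{Hilb} belongs to that circle of ideas.

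\subsection{} Now let $\C$ be a braided fusion category and let $X\in\C$. Put
$$H_i(X)=\bigoplus_{n\ge0}H_i(B_n;X^{\otimes n}).$$
We call $n$ the \emph{weight}. Adding strands on the left makes $H_i(X)$ a module over $H_0(X)=S(X)$, and this module is finitely generated (Proposition \ref{fg}). So it is a coherent sheaf on the cone $\mathrm{Spec}\,S(X)^{\inv}$. Its behavior in large weight is governed by its restriction to the complement of the vertex.

\begin{definition}
A \emph{point} of $X$ is a morphism $x:X\to R$ to a simple commutative algebra $R\in\C$ which is generated by the image of $x$. The \emph{slice} $X_x\in\C_R^0$ is the largest local quotient of the $R$-module $R\otimes X$.
\end{definition}

The zero point is $0:X\to\1$. When $R$ is separable, adjunction shows that the slice can be read off from multiplicities:
\begin{equation}\label{mult}
X_x\cong\bigoplus_M\Hom_\C(X,M)^*\otimes M,
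\end{equation}
where $M$ runs over the simple local $R$-modules.

A point $x$ gives a maximal ideal of $Z=S(X)^{\inv}$, namely the kernel of $Z\to R^{\inv}=\k$. Let $\widehat Z$ be the completion at this ideal. For an $S(X)$-module $M$, put $M^\wedge_x=\widehat Z\otimes_ZM$.

These constructions can be repeated in the category $\C_R^0$. There the object $X_x$ has a point $x':X_x\to R$, induced by $x$, with values in the unit object. The morphisms $X^{\otimes n}\to X_x\otimes_R\cdots\otimes_RX_x$ are $B_n$-equivariant, so they induce a \emph{comparison map} $H_i(X)\to H_i(X_x)$. The following is our main result.

\begin{theorem}[Slice theorem]\label{Slice}
Let $X$ be an object of a braided fusion category, and let $x:X\to R$ be a point. Assume that $R$ is separable, which is automatic in characteristic $0$. Then for every $i\ge0$ the comparison map induces an isomorphism
$$H_i(X)^\wedge_x\ \xrightarrow{\ \sim\ }\ H_i(X_x)^\wedge_{x'}.$$
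\end{theorem}

For $i=0$ and $\C=\mathrm{Rep}(G)$, this is the formal version of Luna's theorem \cite{Lu} for a finite group.

In Example \ref{first}(b), suppose that $X$ is spanned by $r$ conjugacy classes which generate $G$, and let $x$ be its inclusion in the group algebra $R=\k[G]$. Then $\C_R^0$ is the category of vector spaces and $X_x=R^{\oplus r}$. So near $x$ the homology of Hurwitz spaces is that of configuration spaces of points of $r$ colors. This is the form of the answer in \cite{LL2}.

\begin{remark}
Separability is needed. In characteristic $p$, let $\C$ be the category of $\mathbb Z/p$-graded vector spaces. Let $X=\k u$ have degree $1$, let $R=\k[g]/(g^p-1)$, and let $x(u)=g$. For $i=0$ the comparison map is $\k[u]\to R[t]$, $u\mapsto gt$. On completed invariants it is the inclusion of $\k[[t^p-1]]$ in $\k[[t-1]]$, which is not onto.
\end{remark}

\subsection{} In characteristic $0$ and for $n\ge2$, the group $B_n$ has the homology of a circle \cite{Ar}. The slice theorem tells us when the coefficients $X^{\otimes n}$ stably contribute nothing beyond their coinvariants.

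\begin{corollary}\label{Stable}
Let $X$ be an object of a braided fusion category of characteristic $0$. The following are equivalent.
\begin{enumerate}
\item[(a)] $X_x\cong R$ for every nonzero point $x:X\to R$.
\item[(b)] There is a constant $C$ such that the natural morphism
$$H_i(B_n;X^{\otimes n})\longrightarrow S^n(X)\otimes H_i(B_n;\k)$$
is an isomorphism whenever $n\ge C(i+1)$.
\item[(c)] For a single $i\ge2$, we have $H_i(B_n;X^{\otimes n})=0$ for all large $n$.
\end{enumerate}
\end{corollary}

\begin{example}
Let $\C$ be the category of $\mathfrak{sl}_2$ at level $10$, with simple objects $V_0,\dots,V_{10}$, and let $X=V_6$. By \cite{KO}, the only simple commutative algebra other than $\1$ is $R=V_0\oplus V_6$. Its simple local modules are $R$, $V_3\oplus V_7$ and $V_4\oplus V_{10}$. So (a) holds by \eqref{mult}. By Theorem \ref{Slice}, the kernel of $S(X)\to R[t]$ has finite length. Also $V_6\cdot V_6=R$, since $V_6$ is neither an ideal nor invertible. Hence, in a linear range,
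$$H_0(B_n;V_6^{\otimes n})\cong H_1(B_n;V_6^{\otimes n})\cong V_0\oplus V_6,\qquad H_i(B_n;V_6^{\otimes n})=0\quad(i\ge2).$$
\end{example}

\begin{remark}
When $X_x$ has simple summands other than $R$, Theorem \ref{Slice} is a reduction and not a closed formula, because $H_i(X_x)$ then involves the unstable homology of those summands.
\end{remark}

We prove Theorem \ref{Hilb} by showing that $A$-modules are modules over an ordinary ring with a polynomial identity. For Theorem \ref{Slice}, we assemble the chains of the braid groups into a differential graded algebra $F$ and compute $R\otimes^L_FR$. The separability of $R$ splits this complex into a part which sees only $X_x$ and a contractible part. Nakayama's lemma then finishes the proof. The idea of reaching stable homology through a two-sided bar construction, simplified by moving points from one side to the other, is due to Landesman and Levy \cite{LL1}, who carry it out on topological spaces.

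\section{Preliminaries}

\subsection{} Fix a projective generator $P$ of $\C$. For a commutative algebra $A$, put
$$\Lambda=\Lambda(A)=\Hom(P,A\otimes P),\qquad r\cdot s=(m\otimes1)(1\otimes s)r.$$
The module $A\otimes P$ is a compact projective generator. Hence $M\mapsto\Hom(P,M)$ is an equivalence from $A$-modules to left $\Lambda$-modules, and $A$ is Noetherian if and only if $\Lambda$ is left Noetherian. The invariants of $A$ are central in $\Lambda$. A module $M$ is finite over a subalgebra $Z\subseteq A^{\inv}$ if and only if $\Hom(P,M)$ is a finitely generated $Z$-module. In this way the usual facts about finite $Z$-modules apply to $M$.

We write $V=\Hom(P,A)$. It is a finitely generated $\Lambda$-module with $\End_\Lambda(V)=A^{\inv}$. An ideal $J\subseteq A$ gives an ideal $\Lambda(J)=\Hom(P,J\otimes P)$ with $\Lambda/\Lambda(J)=\Lambda(A/J)$. Writing a module $M$ as a quotient of a sum of copies of $P$, we see that
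\begin{equation}\label{ideal}
\Lambda(J)\cdot\Hom(P,M)=\Hom(P,JM).
\end{equation}

We use the following known results. A PI algebra is a $\k$-algebra satisfying a nonzero polynomial identity.
\begin{enumerate}
\item[(F1)] The simple modules of a finitely generated PI algebra are finite dimensional \cite[Chapter 13]{MR}, and its Jacobson radical is nilpotent \cite{Bra}.
\item[(F2)] Every nonzero ideal of a semiprime PI algebra contains a nonzero central element. Inverting the nonzero central elements of a prime PI algebra gives a finite dimensional central simple algebra over the fraction field of the center (Rowen and Posner, see \cite[Chapter 13]{MR}).
\item[(F3)] An algebra of finite length in $\C$ with no nonzero nilpotent ideal is a finite product of simple algebras \cite[Theorem 7.1]{CSZ}.
\end{enumerate}

\subsection{} In this subsection, $A$ is a finitely generated commutative algebra.

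\begin{lemma}\label{PI}
$\Lambda$ is a finitely generated PI algebra.
\end{lemma}

\begin{proof}
Let $Y\subseteq A$ be a generating object containing the unit. Since $P$ is projective, $\Lambda$ is the union of the images of the spaces $\Hom(P,Y^{\otimes n}\otimes P)$. Since $Y\otimes P$ is projective, its identity is a finite sum $\sum\iota_a\pi_a$ with $\pi_a:Y\otimes P\to P$ and $\iota_a:P\to Y\otimes P$. So any $f:P\to Y^{\otimes n}\otimes P$ equals $\sum(1\otimes\iota_a)(1\otimes\pi_a)f$. By induction on $n$, the space $\Hom(P,Y\otimes P)$ generates $\Lambda$.

By duality, $\Lambda=\Hom(W,A)$, where $W$ is the tensor product of $P$ with a dual of $P$. In these terms
$$r_1\cdots r_n=m_n\circ(r_1\otimes\cdots\otimes r_n)\circ w.$$
Here $m_n$ is the $n$-fold product of $A$, and $w:W\to W^{\otimes n}$ inserts coevaluations. The morphism $m_n$ is $B_n$-invariant and the braiding is natural. Thus for each permutation $\sigma$ there is $w_\sigma\in\Hom(W,W^{\otimes n})$, independent of the $r_j$, with
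$$r_{\sigma(1)}\cdots r_{\sigma(n)}=m_n\circ(r_1\otimes\cdots\otimes r_n)\circ w_\sigma.$$
We now count dimensions, as in Regev's theory of codimensions. We have $\dim\Hom(W,W^{\otimes n})\le\mathrm{FPdim}(W)^{n+1}<n!$ for large $n$. A linear relation among the $w_\sigma$ is a multilinear identity of $\Lambda$.
\end{proof}

\begin{proposition}\label{Null}
\begin{enumerate}
\item[(a)] The simple quotients of $A$ have finite length, and the intersection $N$ of the maximal ideals of $A$ is nilpotent.
\item[(b)] Suppose $A$ has no nonzero nilpotent ideal. Then the image $\overline\Lambda$ of $\Lambda$ in $\End_\k(V)$ is semiprime, and every nonzero ideal of $A$ contains a nonzero invariant.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By (F1), every simple $A$-module $L$ has finite length. This applies in particular to the simple quotients of $A$. The algebra $A/\Ann(L)$ embeds in $L\otimes L^*$, so it has finite length. Each of its nonzero ideals $J$ satisfies $JL=L$, so none is nilpotent. By (F3), $\Ann(L)$ is an intersection of maximal ideals, and hence $NL=0$. Thus $\Lambda(N)$ lies in the Jacobson radical of $\Lambda$. By (F1) and \eqref{ideal}, $N$ is nilpotent.

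(b) Now $N=0$. So $V$ embeds in the product of its simple quotients $\Hom(P,A/\m)$, where $\m$ runs over the maximal ideals. Hence $\overline\Lambda$ has zero Jacobson radical and is semiprime. If $J\neq0$, the image of $\Lambda(J)$ in $\overline\Lambda$ is nonzero by \eqref{ideal}. By (F2) it contains a nonzero central element. This is a $\Lambda$-linear endomorphism of $V$ with image in $\Hom(P,J)$, so it is an invariant lying in $J$.
\end{proof}

\subsection{}\label{complex} We finally set up the complexes which compute braid group homology. Let $X\in\C$ and $A=S(X)$. For $a+b=q$, put
$$\Delta_{a,b}=\sum_\sigma\mathrm{sgn}(\sigma)\,\widetilde\sigma:X^{\otimes q}\to X^{\otimes a}\otimes X^{\otimes b}.$$
Here $\sigma$ runs over the permutations which bring $a$ of the factors to the front, keeping their order and the order of the remaining ones, and $\widetilde\sigma\in B_q$ is the positive reduced lift of $\sigma$.

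Let $F$ be the tensor algebra on $U=\bigoplus_{q\ge1}U_q$, where $U_q=X^{\otimes q}$ has weight $q$ and homological degree $q-1$. Give $F$ the derivation which restricts on $U_q$ to
$$\sum_{a,b\ge1,\ a+b=q}(-1)^a\Delta_{a,b}:U_q\to\bigoplus U_a\otimes U_b.$$
The weight $n$ part of $F$ has one copy of $X^{\otimes n}$ for each composition of $n$. It is the tensor product, over $\k B_n$, of $X^{\otimes n}$ with the standard finite free resolution of the trivial $B_n$-module (\cite{DS}; see \cite{ETW} for the description by shuffles). Hence $H_p(F)=H_p(X)$ as a module over $H_0(F)=A$.

Let $x:X\to R$ be a point. Then $R$ is a right $F$-module through $F\to A\to R$. As $F$ is a tensor algebra, there is an exact sequence
$$0\to R\otimes U\otimes F\to R\otimes F\to R\to0.$$
The cone of the first map is a right differential graded $F$-module which is free as a graded module. Tensoring it over $F$ with a differential graded module $N$ in degrees $\ge0$, we obtain a complex
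$$K(x,N)=\bigoplus_{q\ge0}R\otimes X^{\otimes q}\otimes N,$$
in which $X^{\otimes q}$ has degree $q$. It is exact in $N$, and $K(x,F)\to R$ is a quasi-isomorphism.

If $N$ is an $A$-module, then $U_q$ acts by zero on $R$ and $N$ for $q\ge2$. So only $\Delta_{1,q-1}$ and $\Delta_{q-1,1}$ contribute to the differential, which is
\begin{equation}\label{diff}
d=\sum_{j=1}^q(-1)^{j-1}\partial_j,\qquad\partial_j=\lambda_j-\rho_j.
\end{equation}
Here $\lambda_j$ moves the $j$-th factor $X$ to the left by $c_{X^{\otimes(j-1)},X}$ and multiplies it into $R$ using $x$. The morphism $\rho_j$ moves it to the right by $c_{X,X^{\otimes(q-j)}}$ and lets it act on $N$. For general $N$, filtering by $q$ gives a first quadrant spectral sequence
\begin{equation}\label{ss}
E^2_{q,p}=H_qK(x,H_p(N))\ \Longrightarrow\ H_{p+q}K(x,N).
\end{equation}

For an $A$-module $N$, the algebra $A$ acts on the terms of $K(x,N)$ in two ways. It acts by left multiplication on $R$. It also acts on $N$, after being moved there by $c_{A,R\otimes X^{\otimes q}}$.

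\begin{lemma}\label{hom}
Both actions commute with $d$, and they agree on homology.
\end{lemma}

\begin{proof}
The first action clearly commutes with $d$. Let $h=c_{X,R}\otimes1:X\otimes K_q\to K_{q+1}$. By naturality, $\partial_{j+1}h=h(1\otimes\partial_j)$ for $j\ge1$. So $dh+h(1\otimes d)=\partial_1h$. As $R$ is commutative, $\partial_1h$ is the difference of the two actions of $X$. The lemma follows because $X$ generates $A$.
\end{proof}

\section{Proof of Theorem \ref{Hilb}}

In this section, a \emph{graded algebra} is a quotient of some $S(X)$ by a homogeneous ideal, and $A_+$ is its part of positive weight. If a graded algebra has a nonzero nilpotent ideal, then passing to leading terms gives a homogeneous one. It then also has a nonzero finitely generated homogeneous ideal of square zero.

\subsection{Noetherianity.} It suffices to treat graded algebras $A$.

We first show that a proper homogeneous ideal $I$ is finitely generated if $A/I$ is Noetherian. Let $K$ be the kernel of the multiplication $A\otimes X\to A/I$. Then $K/(I\otimes X)$ is a submodule of $(A/I)\otimes X$, so it is finitely generated. Multiplication maps it onto $I/A_+I$. By the graded Nakayama lemma, $I$ is finitely generated.

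Suppose $A$ is not Noetherian. By the last paragraph, the homogeneous ideals with non-Noetherian quotient are closed under unions of chains. By Zorn's lemma, we may assume that every proper graded quotient of $A$ is Noetherian.

Suppose $A$ has a nonzero finitely generated homogeneous ideal $J$ with $J^2=0$. Then each $A\otimes Y$ is an extension of two finitely generated $A/J$-modules, and so $A$ is Noetherian. Hence $A$ has no nonzero nilpotent ideal. Since $A_+\ne0$, Proposition \ref{Null} gives a nonzero homogeneous invariant $z$ of positive weight. It is central in $\Lambda$, and $\Lambda/z\Lambda$ is left Noetherian.

A standard argument now gives a contradiction. The ring $\Lambda$ is nonnegatively graded and not left Noetherian, so there is a left ideal $L$ which is maximal among the homogeneous ones that are not finitely generated. Put $L'=\{r:zr\in L\}\supseteq L$. Then $L/zL'$ embeds in $\Lambda/z\Lambda$, so it is finitely generated. If $L'\ne L$, then $L'$ is finitely generated, and hence so is $L$. If $L'=L$, then $L$ is finitely generated by the graded Nakayama lemma. This proves (a).

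\subsection{Lifting invariants.} Part (b) needs two lemmas.

\begin{lemma}\label{lift}
Suppose $\C$ is semisimple or $\mathrm{char}\,\k=p>0$. If $J$ is a nilpotent ideal of a commutative algebra $A$, then each invariant $z$ of $A/J$ has a positive power which lifts to $A^{\inv}$.
\end{lemma}

\begin{proof}
In the semisimple case $z$ itself lifts. In characteristic $p$ we may assume $J^2=0$. Pulling back along $z$ gives an extension $0\to J\to E\to\1\to0$ with a morphism $E\to A$. Its class $o(z)\in\Ext^1(\1,J)$ is the obstruction to lifting $z$.

The product $E^{\otimes p}\to A$ kills the subobjects with two factors $J$. The quotient of $E^{\otimes p}$ by these is an extension of $\1$ by $J^{\oplus p}$, with class $(o(z),\dots,o(z))$. On each copy of $J$ the product is multiplication by $z^{p-1}$. Hence $o(z^p)=p\,z^{p-1}o(z)=0$.
\end{proof}

\begin{lemma}\label{tors}
Let $A\ne0$ be a finitely generated commutative algebra with no nonzero nilpotent ideal, on which every nonzero invariant acts injectively. Then one nonzero invariant kills the whole $A^{\inv}$-torsion submodule of $\Ext^1(\1,A)$.
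\end{lemma}

\begin{proof}
The center $Z_0$ of $\overline\Lambda$ lies in $A^{\inv}$, so it is a domain. By Proposition \ref{Null} and (F2), $\overline\Lambda$ is prime. Let $Q$ be the fraction field of $Z_0$, and write a subscript $Q$ for localization. By (F2), $\overline\Lambda_Q$ is a central simple $Q$-algebra. The space $V_Q$ contains $V$ and has finite dimension over $Q$.

Since $V$ is finitely generated over $\Lambda$, the commutant of $\overline\Lambda_Q$ in $\End_Q(V_Q)$ is $A^{\inv}_Q$, which is commutative. By the double centralizer theorem, this commutant is $Q$ and $\overline\Lambda_Q=\End_Q(V_Q)$. So every $Q$-linear endomorphism of $V_Q$ preserves $V$ after multiplication by some nonzero element of $Z_0$.

Resolve $\1$ by finite sums of copies of $P$. Then $\Ext^*(\1,A)$ is the cohomology of a complex $C^0\xrightarrow{d}C^1\to\cdots$ whose terms are finite sums of copies of $V$. Choose a $Q$-linear map $h:C^1_Q\to C^0_Q$ with $dhd=d$. Choose $0\ne a\in Z_0$ with $ah(C^1)\subseteq C^0$. If a cocycle $y\in C^1$ has torsion class, then $y\in d(C^0_Q)$. So $ay=d(ahy)$ is a coboundary.
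\end{proof}

\subsection{Finiteness over the invariants.} Assume that $\C$ is semisimple or $\mathrm{char}\,\k>0$. We claim that $A/A^{\inv}_+A$ has finite length for every graded algebra $A$.

This claim implies (b). Indeed, by (a), finitely many homogeneous invariants generate the ideal $A^{\inv}_+A$. By the graded Nakayama lemma, $A$ is finite over the subalgebra $Z_1$ which they generate. The same then holds for any quotient $A_1$ of $A$. So $A_1^{\inv}\subseteq\Hom(P,A_1)$ is a finite $Z_1$-module.

Suppose the claim fails for $A$. By (a), we may assume that it holds for all proper graded quotients of $A$. If $J\ne0$ is a homogeneous nilpotent ideal, Lemma \ref{lift} shows that $A/(J+A^{\inv}_+A)$ has finite length. Then $A_+$ is nilpotent modulo $A^{\inv}_+A$, a contradiction. So $A$ has no nonzero nilpotent ideal, and $A^{\inv}_+\neq0$ by Proposition \ref{Null}.

We now choose a nonzero homogeneous $z\in A^{\inv}_+$ and an integer $k\ge1$ with the following property. Writing $\overline A=A/\Ann(z)$,
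\begin{equation}\label{bounded}
z^k\text{ kills every element of }\Ext^1(\1,\overline A)\text{ that is killed by a power of }z.
\end{equation}
If some such $z$ has $\Ann(z)\ne0$, we take that one. Then $\overline A$ is a proper quotient, so it is finite over its finitely generated algebra of invariants. Thus $\Ext^1(\1,\overline A)$ is a Noetherian module, and $k$ exists. Otherwise all nonzero homogeneous invariants act injectively, hence all nonzero invariants do. Let $a$ be the invariant given by Lemma \ref{tors}, and let $a_0$ be a nonzero homogeneous component of $a$. Take for $z$ a nonzero homogeneous multiple of $a_0$ of positive weight. The $z$-power torsion is a graded submodule killed by $a$, hence by $a_0$. So \eqref{bounded} holds with $k=1$.

As $A$ has no nonzero nilpotent ideal, $\Ann(z^j)=\Ann(z)$, and so $z^jA\cong\overline A$ for all $j\ge1$. Let $y$ be an invariant of $A/zA$. By Lemma \ref{lift}, some power $y'$ of $y$ lifts to an invariant $w$ of $A/z^{k+1}A$. The obstruction to lifting $w$ to $A$ is a class
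$$o(w)\in\Ext^1(\1,z^{k+1}A)=\Ext^1(\1,\overline A).$$
It maps to zero in $\Ext^1(\1,A)$. Composing with $A\to\overline A$ gives $z^{k+1}o(w)=0$. By \eqref{bounded}, $z^ko(w)=0$. But $z^ko(w)$ is the image of $o(w)$ in $\Ext^1(\1,zA)$, which is the obstruction to lifting $y'$.

So every invariant of $A/zA$ has a power which lifts to $A$. The claim holds for $A/zA$ and $z$ is invariant, so the claim holds for $A$. This contradiction proves (b). \qed

\section{Proof of Finite Generation of Homology for Fusion $\C$}

From now on $\C$ is a braided fusion category. We fix $X\in\C$ and write $A=S(X)$, $Z=A^{\inv}$ and $H_p=H_p(X)$. Given Theorem \ref{Hilb}, the next proposition follows by the method of \cite{EVW} (compare \cite{BM,ES}). We include the proof for completeness.

\begin{proposition}\label{fg}
\begin{enumerate}
\item[(a)] Each $H_p$ is a finitely generated $A$-module, hence a finite $Z$-module.
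\item[(b)] Let $z\in Z$ be homogeneous of weight $e>0$ (we allow $z=0$), and suppose that $A/zA$ has finite length. Then there is a constant $C$ such that
$$z:H_p(B_n;X^{\otimes n})\to H_p(B_{n+e};X^{\otimes(n+e)})$$
is an isomorphism for $n\ge C(p+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a finitely generated graded $A$-module $M$, put $T_q(M)=H_qK(0,M)$, using the zero point. Thus $T_0(M)=M/A_+M$. Under the second action in Lemma \ref{hom}, $T_q(M)$ is killed by $A_+$, and it is finitely generated by Theorem \ref{Hilb}. So it has finite length.

Consider \eqref{ss} for $N=F$ and $x=0$. It preserves weights and converges to $\1$ in degree $0$. Let $p\ge1$ and $j\in\{0,1\}$. No nonzero differential leaves $E^r_{j,p}$ for $r\ge2$. Therefore
\begin{equation}\label{filt}
T_j(H_p)\text{ is filtered by subquotients of }T_{j+r}(H_{p-r+1}),\quad2\le r\le p+1.
\end{equation}
By induction on $p$, the object $T_0(H_p)$ has finite length. This gives (a).

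For (b), let $|M|$ denote the largest weight in which $M$ is nonzero, and let $M[z]$ be the kernel of $z$ on $M$. Put
$$s(M)=\max\bigl(|M/zM|,\ |M[z]|+e\bigr),\qquad D=s(A)<\infty.$$
Since $z$ kills $T_q(M)$, this object embeds in the $q$-th homology of the cone of $z$ on $K(0,M)$. That homology is filtered by subquotients of $X^{\otimes q}\otimes M/zM$ and of $X^{\otimes(q-1)}\otimes M[z]$, the latter with weights raised by $e$. Hence
$$|T_q(M)|\le s(M)+q.$$

Conversely, choose an exact sequence $0\to N\to A\otimes T_0(M)\to M\to0$ inducing the identity on $T_0(M)$. Then $T_0(N)$ is a quotient of $T_1(M)$, so $N$ is generated in weights at most $|T_1(M)|$. The snake lemma for multiplication by $z$ gives
$$s(M)\le D+\max\bigl(|T_0(M)|,|T_1(M)|\bigr).$$
Combining the two inequalities with \eqref{filt}, we get
$$s(H_p)\le D+\max_{2\le r\le p+1}\bigl(s(H_{p-r+1})+r+1\bigr).$$
By induction, $s(H_p)\le D+p(D+3)$. This gives (b).
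\end{proof}

\section{Proof of Theorem \ref{Slice}}

\subsection{} Fix a point $x:X\to R$ with $R$ separable. Let $\m$ be the kernel of $A\to R$, and let $\n=\m\cap Z$. We claim that
\begin{equation}\label{primary}
\m^k\subseteq\n A\subseteq\m\quad\text{for some }k.
\end{equation}
The algebra $A/\n A$ has finite length by Theorem \ref{Hilb}. By semisimplicity its invariants are $Z/\n=\k$, and the invariants of its nonzero quotients are also $\k$. Two distinct maximal ideals would give a quotient which is a product of two nonzero algebras. So $\m/\n A$ is the only maximal ideal, and it is nilpotent by Proposition \ref{Null}. This proves \eqref{primary}.

We use primes for the objects attached to $X'=X_x$ and its point $x'$ in the category $\C_R^0$. So we have $A'$, $Z'$, $\m'$, $\n'$, $F'$, $H'_p$, and complexes
$$K'(N)=\bigoplus_q(X')^{\otimes_Rq}\otimes_RN.$$
Everything proved so far applies to them. Hats denote completion at $\n$ or at $\n'$, and we abbreviate $K(x,N)$ to $K(N)$.

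The braiding of $\C_R^0$ is induced by $c$. Hence $X\to X'$ induces a morphism of differential graded algebras $F\to F'$. For each differential graded $F'$-module $N$, it also induces a chain map
$$\theta_N:K(N)\to K'(N).$$

\subsection{A contraction.} The following proposition is the main step.

\begin{proposition}\label{key}
Let $N$ be a local $R$-module, regarded as an $A'$-module through $x'$. Then $\theta_N$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Since $R$ is the unit object of $\C_R^0$ and $X'$ acts on both sides through $x'$, we have $\lambda_j=\rho_j$ on $K'(N)$. So $K'(N)$ has zero differential. We will show that $K=K(N)$ is the direct sum of $K'(N)$ and a contractible complex.

\emph{Step 1: an idempotent.} Let $E=R\otimes R$, with product $(m\otimes m)(1\otimes c_{R,R}\otimes1)$. As $R$ is commutative, $m:E\to R$ is a morphism of algebras. Let $J$ be its kernel. Let $\iota_1,\iota_2:R\to E$ be the two inclusions, and put
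$$\delta=(\iota_1-\iota_2)\circ x:X\to E.$$
The ideal $J$ is generated by the image of $\iota_1-\iota_2$. Since $x$ generates $R$, it is also generated by the image of $\delta$.

The algebra $E$ is a tensor product of separable algebras, so it is separable, and its bimodules are semisimple. Hence $J=fE$ for a central idempotent $f\in\Hom(\1,E)$. Put $e=1-f$, so that $e\delta=\delta e=0$. Applying $\delta$ and multiplying gives an epimorphism $E\otimes X\otimes E\to J$. Since $\C$ is semisimple, there is
$$\eta:\1\to E\otimes X\otimes E$$
which maps to $f$. Multiplying its first factor by $f$, we may assume that this factor lies in $fE$.

\emph{Step 2: absorption.} For any objects $Y_1,Y_2$, define a morphism
$$R\otimes Y_1\otimes E\otimes Y_2\otimes N\to R\otimes Y_1\otimes Y_2\otimes N$$
as follows. Move the first factor of $E$ to the left by $c_{Y_1,R}$ and multiply it into $R$. Move the second factor to the right by $c_{R,Y_2}$ and let it act on $N$. We call this \emph{absorbing} $E$. It is natural in $Y_1$ and $Y_2$, and absorbing the unit of $E$ is the identity. On
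$$R\otimes Y_1\otimes E\otimes Y_2\otimes E\otimes Y_3\otimes N$$
it obeys two rules.
\begin{enumerate}
\item[(i)] The two copies of $E$ can be absorbed in either order.
\item[(ii)] If $Y_2=\1$, absorbing both is the same as absorbing their product.
\end{enumerate}
To see this, call the strands of the first copy $u_1,u_2$ and those of the second $v_1,v_2$. In both orders, $u_2$ crosses over $v_1$, and the crossings with the $Y_j$ are the same. If we absorb the first copy first, there is one further crossing, of $u_2$ over $v_2$. In the other order, the one further crossing is of $u_1$ over $v_1$. In each case the two strands involved are then multiplied together, so the further crossing can be deleted by commutativity of $R$. This proves (i). If $Y_2=\1$, the remaining crossing of $u_2$ over $v_1$ is the one in the product of $E$. This proves (ii).

By \eqref{diff}, the morphism $\partial_i$ applies $\delta$ to the $i$-th factor $X$ and absorbs the result.

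\emph{Step 3: splitting the complex.} For $0\le j\le q$, let $e_j$ be the endomorphism of $K_q=R\otimes X^{\otimes q}\otimes N$ which inserts $e$ after the first $j$ factors $X$ and absorbs it. Put $f_j=1-e_j$. By (i) and (ii), the $e_j$ are commuting idempotents, and
$$\partial_ie_j=e_j\partial_i\quad(j<i-1),\qquad\partial_ie_{i-1}=e_{i-1}\partial_i=0.$$
On $K_q$, define
$$\pi_s=e_0\cdots e_{s-1}f_s\quad(0\le s\le q),\qquad\pi_\infty=e_0\cdots e_q,$$
and put $\pi_s=0$ for finite $s>q$. These are orthogonal idempotents with sum $1$. The relations above give
$$\partial_i\pi_s=\pi_s\partial_i=0\quad(i\le s\le\infty),\qquad\partial_i\pi_s=\pi_s\partial_i\quad(i>s).$$
So $K$ is the direct sum of the subcomplexes $\pi_sK$. The differential vanishes on $\pi_\infty K$. For finite $s$, it equals $\sum_{i>s}(-1)^{i-1}\partial_i$ on $\pi_sK$.

\emph{Step 4: $\pi_sK$ is contractible for finite $s$.} For $q\ge s$, let $h:K_q\to K_{q+1}$ insert $\eta$ after the first $s$ factors $X$ and absorb its two copies of $E$. By (i), $h$ commutes with $e_j$ for $j<s$. By (ii) and the normalization of $\eta$, we have $f_sh=h$. So $h$ preserves $\pi_sK$. Again by (i) and (ii),
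$$\partial_{s+1}h=f_s,\qquad\partial_{i+1}h=h\partial_i\quad(i>s).$$
Hence $dh+hd=(-1)^s$ on $\pi_sK$.

\emph{Step 5: $\pi_\infty K\cong K'(N)$.} The object $\pi_\infty K_q$ is the quotient of $K_q$ by the images of $f_0,\dots,f_q$. The ideal $fE$ is generated by the image of $\iota_1-\iota_2$. So by (i) and (ii), dividing by the image of $f_j$ imposes the following relation.
\begin{enumerate}
\item[$(*_j)$] A copy of $R$ placed after the first $j$ factors $X$ gives the same result whether it is absorbed to the left or to the right.
\end{enumerate}
Let $M=R\otimes X$, with left action $\mu$. It has two right actions, $\mu\circ c_{M,R}$ and $\mu\circ c_{R,M}^{-1}$. The image $I$ of their difference is a submodule, and $M/I=X'$ by the definition of a local module.

Use the first right action to form tensor products over $R$, so that $R\otimes X^{\otimes q}=M^{\otimes_Rq}$. The relation $(*_q)$ then turns $K_q$ into $M^{\otimes_Rq}\otimes_RN$.

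Suppose that $(*_j)$ has been imposed, with $j\ge1$. Take a copy of $R$ just after the $j$-th factor $X$, and move it in front of that factor by the isomorphism $c_{R,X}^{-1}$. Absorbing it from there to the left gives the second right action on the $j$-th factor $M$. Absorbing it to the right undoes the crossing, and by $(*_j)$ the result is the first right action on that factor. Thus, given $(*_j)$, the relation $(*_{j-1})$ says exactly that $I$ is killed in the $j$-th factor.

By descending induction on $j$ and right exactness of $\otimes_R$, the quotient of $K_q$ by all the relations is $(X')^{\otimes_Rq}\otimes_RN$. The quotient map is $\theta_N$. Its kernel is the sum of the $\pi_sK$ with $s$ finite, which is contractible by Step 4.
\end{proof}

\begin{corollary}\label{key2}
$\theta_N$ is a quasi-isomorphism for every finitely generated $\widehat{A'}$-module $N$ in the ind-completion of $\C_R^0$.
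\end{corollary}

\begin{proof}
Let $\Phi(N)$ be the cone of $\theta_N$. This is an exact $\widehat{Z'}$-linear functor of $N$, and the terms of $\Phi(N)$ are finite over $\widehat{Z'}$. By Proposition \ref{key}, $\Phi(N)$ is acyclic if $\m'N=0$. By \eqref{primary} for $A'$, it is therefore acyclic if $\n'N=0$.

Let $L$ be the ordinary Koszul complex on a finite set of generators of $\n'$. The homology of the bounded complex $L\otimes_{Z'}N$ is killed by $\n'$. So the total complex of $\Phi(L\otimes_{Z'}N)=L\otimes_{Z'}\Phi(N)$ is acyclic. If $H$ were the lowest nonzero homology of $\Phi(N)$, then $H/\n'H$ would be a homology object of this total complex. But $H/\n'H\ne0$ by Nakayama's lemma.
\end{proof}

\subsection{Comparison of homology.} Let $\varphi_p:\widehat{H_p}\to\widehat{H'_p}$ be the completed comparison map. Completion is flat, and by Lemma \ref{hom} the homology of $K(H_p)$ is killed by $\n$. So $K(H_p)\to K(\widehat{H_p})$ is a quasi-isomorphism. The same holds for $K'(H'_p)\to K'(\widehat{H'_p})$. Together with Corollary \ref{key2}, this identifies the map $H_qK(H_p)\to H_qK'(H'_p)$ with
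\begin{equation}\label{E2}
H_qK(\varphi_p):H_qK(\widehat{H_p})\to H_qK(\widehat{H'_p}).
\end{equation}

We prove that $\varphi_p$ is an isomorphism by induction on $p$. Assume this for all smaller indices. Let $F_{\ge p}\subseteq F$ be the differential graded submodule consisting of the cycles of degree $p$ and everything of higher degree. Define $F'_{\ge p}$ in the same way.

By the induction hypothesis, \eqref{E2} and \eqref{ss}, the map $K(F/F_{\ge p})\to K'(F'/F'_{\ge p})$ is a quasi-isomorphism. So is $K(F)\to K'(F')$, since both sides resolve $R$. Hence so is
$$K(F_{\ge p})\to K'(F'_{\ge p}).$$
The spectral sequence \eqref{ss} for $F_{\ge p}$ vanishes below row $p$. Therefore $H_pK(F_{\ge p})=H_0K(H_p)$, and $H_{p+1}K(F_{\ge p})$ maps onto $H_1K(H_p)$. The same holds with primes. We conclude that \eqref{E2} is an isomorphism for $q=0$ and an epimorphism for $q=1$.

For any $A$-module $M$ we have $H_0K(M)=M/\m M$. So $\widehat{H'_p}=\mathrm{im}\,\varphi_p+\m\widehat{H'_p}$. Iterating and using \eqref{primary}, we get
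$$\widehat{H'_p}=\mathrm{im}\,\varphi_p+\n\widehat{H'_p}.$$
By Proposition \ref{fg}, $\widehat{H_p}$ is finite over the complete ring $\widehat Z$. The module $\widehat{H'_p}$ is $\n$-adically separated, because it is finite over $\widehat{Z'}$ and $\n$ maps into $\n'$. By successive approximation, $\varphi_p$ is onto.

Let $N$ be the kernel of $\varphi_p$. In the exact sequence
$$H_1K(\widehat{H_p})\to H_1K(\widehat{H'_p})\to N/\m N\to H_0K(\widehat{H_p})\to H_0K(\widehat{H'_p}),$$
the first map is onto and the last is injective. So $N=\m N$, and \eqref{primary} gives $N=\n N$. As $N$ is finite over $\widehat Z$, it is zero. This completes the induction and proves Theorem \ref{Slice}. \qed

\section{Proof of Corollary \ref{Stable}}

Let $\mathrm{char}\,\k=0$. Every maximal ideal $\n$ of $Z$ comes from a point, since $A/\n A$ is nonzero of finite length and so has a simple quotient. As $A_+$ is nilpotent modulo $Z_+A$, only the zero point gives $\n=Z_+$. Hence a finitely generated graded $A$-module has finite length if and only if its completions at all nonzero points vanish.

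By \cite{Ar}, $H_i(B_n;\k)=0$ for $i\ge2$. Also $H_1(B_n;\k)=\k$ for $n\ge2$, compatibly with adding strands. In particular, (b) implies (c).

\medskip

\emph{(a) implies (b).} Let $G_i=\bigoplus_nS^n(X)\otimes H_i(B_n;\k)$. Thus $G_0=A$, $G_1=A_{\ge2}$, and $G_i=0$ for $i\ge2$. Let $x:X\to R$ be a nonzero point. By (a), $x':X_x\to R$ is an isomorphism. So
$$H'_0=R[t],\qquad H'_1=t^2R[t],\qquad H'_i=0\quad(i\ge2),$$
and $\n'=(t-1)$. The comparison map factors as $H_i\to G_i\to H'_i$. Theorem \ref{Slice} for $i=0$ shows that $G_i\to H'_i$ is an isomorphism on completions, for every $i$. Theorem \ref{Slice} for general $i$ then shows the same for $H_i\to G_i$. This holds at all nonzero points. So the kernel and cokernel of $H_i\to G_i$ have finite length, and this map is an isomorphism in large weight.

We have also shown that $\widehat Z\cong\k[[t-1]]$ at every maximal ideal other than $Z_+$. So $Z$ has Krull dimension at most $1$, and there is an invariant $z$ as in Proposition \ref{fg}(b). For a suitable $C$, multiplication by $z$ is an isomorphism on both $H_i$ and $G_i$, starting from any weight $n\ge C(i+1)$. Applying a high power of $z$, we see that $H_i\to G_i$ is an isomorphism in all these weights.

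\medskip

\emph{(c) implies (a).} Let $i\ge2$, and suppose that $X_x\not\cong R$ for some nonzero point $x$. In $\C_R^0$, write $X_x=R\oplus Y$, where $Y=\ker x'\neq0$. Let $t\in Z'$ be the generator given by the summand $R$, so that $x'(t)=1$.

Grade $H'_i$ by the number of factors $Y$. The part with no such factor is $\bigoplus_nH_i(B_n;\k)\otimes R=0$. So the part $M$ with exactly one factor $Y$ is a quotient module of $H'_i$, on which $Y$ acts by zero. By Shapiro's lemma,
$$M=\bigoplus_nH_i(B_{n,1};\k)\otimes Y,$$
where $B_{n,1}\subseteq B_{n+1}$ consists of the braids whose permutation fixes the last strand. This is the Artin group of type $\mathsf B_n$, and its Betti numbers are nonzero in all degrees $i\le n$ \cite{Bri}.

By Proposition \ref{fg}, $M$ is thus a finite graded $\k[t]$-module of infinite length. So $M/(t-1)M\ne0$, and this module is killed by $\m'$. Hence $\widehat{H'_i}\ne0$. By Theorem \ref{Slice}, $H_i$ has nonzero completion at $x$. So $H_i(B_n;X^{\otimes n})\ne0$ for infinitely many $n$. This holds for every $i\ge2$, so (c) fails. \qed

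\end{document}
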